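\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bS}{\mathbf S}
\newcommand{\bY}{\mathbf Y}
\newcommand{\cmp}{\mathsf c}
\newcommand{\und}{\quad\mbox{ and }\quad}

\begin{document}

\title[The $3k-4$ Theorem modulo a Prime]{The $3k-4$ Theorem modulo a Prime: Linear Growth and Optimal Density for $A+B$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be any prime, let $A,\,B\subseteq G=\Z/p\Z$ be nonempty with $|A|\geq |B|$ and $A+B\neq G$, write $|A+B|=|A|+|B|+r$, and let $C=-\,G\setminus(A+B)$. The $3k-4$ conjecture modulo $p$ predicts when $A$, $B$ and $C$ lie in arithmetic progressions with one common difference, each having at most $r+1$ additional terms. We prove this conclusion under the optimal density condition $|A+B|\leq p-r-3$ whenever $|A+B|\leq |A|+(1+\frac16)|B|-3$. Under the condition $|A+B|\leq p-9(r+3)$, we prove it whenever $|A+B|\leq |A|+(1+\frac12)|B|-3$. The constants $\frac16$ and $\frac12$ replace the values $0.01$ and $0.0527$ obtained by Grynkiewicz. If $|A|\geq 3|B|$, they increase to $\frac13$ and to the best possible value $1$. The proof uses linear algebra in a field extension of degree $p$, and needs neither exponential sums nor Pl\"unnecke's inequality.
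\end{abstract}

\maketitle

\section{Introduction}

For subsets $A$ and $B$ of an abelian group $G$, we write
$$A+B=\{a+b:\;a\in A,\,b\in B\}\und A^\cmp=G\setminus A,$$
and $nA$ stands for the sum of $n$ copies of $A$. For $u\in G$, we let $\ell_u(A)$ be the least length of an arithmetic progression with difference $u$ that contains $A$.

Sets of integers with a very small sumset are described by Freiman's $3k-4$ Theorem. The form below combines work of Freiman, Lev and Smeliansky, Stanchescu, and Bardaji and Grynkiewicz; see \cite{book}.

\begin{theorem}[$3k-4$ Theorem]\label{thm-Z}
Let $A,\,B\subseteq\Z$ be finite and nonempty with $|A|\geq|B|$ and $|A+B|=|A|+|B|+r\leq |A|+2|B|-3-\delta$, where $\delta=1$ if $A$ is a translate of $B$ and $\delta=0$ if not. Then, for some $u$, we have $\ell_u(A)\leq |A|+r+1$ and $\ell_u(B)\leq |B|+r+1$, and $A+B$ contains a progression with difference $u$ and length $|A|+|B|-1$.
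\end{theorem}

Modulo a prime, the complement of the sumset plays the same role as the two summands, so it must also be assumed large in terms of $r$. The expected statement is the following.

\begin{conjecture}[{\cite[Conjecture 1.2]{G}}]\label{conj}
Let $G=\Z/p\Z$ with $p$ prime, let $A,\,B\subseteq G$ be nonempty with $|A|\geq |B|$ and $A+B\neq G$, and let $C=-(A+B)^\cmp$. If
$$|A+B|=|A|+|B|+r\leq\min\{|A|+2|B|-3-\delta_B,\;p-r-3-\delta_C\},$$
then there is a nonzero $u\in G$ such that
\begin{equation}\label{goal}
\ell_u(X)\leq |X|+r+1\quad\mbox{ for all $X\in\{A,B,C\}$}.
\end{equation}
\end{conjecture}

The corrections $\delta_B,\,\delta_C\in\{0,1\}$ vanish unless two of the three sets are translates, and we will not need their definition. Examples in \cite{G} show that neither term of the minimum can be raised. Partial results assume $|A+B|\leq |A|+(1+\alpha)|B|-3$ for some $\alpha\in(0,1]$, along with a bound on the density. We recall the main ones and refer to \cite{G} for a full account.

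\textbf{Low and Mid-Range Density.} Rectification methods give the conjectured value of $\alpha$ when $r/p$ is below an extremely small constant \cite{GR} \cite[Theorem 21.8]{book}. For $A=B$, Freiman \cite{Fr} obtained $\alpha=0.4$, and R\o dseth \cite{Ro} showed that $|A|\leq p/10.7$ suffices for this. Again for $A=B$, and for sets that are not too small, Lev and Shkredov \cite{LSh} reached $\alpha=0.59$ for $|A|<0.0045p$, and Lev and Serra \cite{LSe} reached $\alpha=0.7652$ for $|A|<1.25\cdot10^{-6}p$. Huicochea \cite{Hu} treated distinct summands subject to conditions on their relative sizes.

\textbf{High Density.} Candela, Gonz\'alez-S\'anchez and Grynkiewicz \cite{CGG} obtained $\alpha=0.136$ for $A=B$ with $|2A|\leq\frac34p$. For arbitrary summands, Grynkiewicz \cite[Theorem 1.3]{G} obtained $\alpha=0.0527$ when $|A+B|\leq p-9(r+3)$.

\textbf{Optimal Density.} Serra and Z\'emor \cite{SZ} reached the conjectured density with $\alpha=0.0001$, for $A=B$ and $p$ large. The main theorem of Grynkiewicz \cite[Theorem 1.4]{G} gives $\alpha=0.01$ for all primes and arbitrary summands.

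\medskip

Our main result raises this last constant to $\frac16$, still for every prime.

\begin{theorem}\label{thm-optimal}
Let $G=\Z/p\Z$ with $p$ prime, let $A,\,B\subseteq G$ be nonempty with $|A|\geq |B|$ and $A+B\neq G$, and let $C=-(A+B)^\cmp$. If
$$|A+B|=|A|+|B|+r\leq\min\Big\{|A|+\frac76|B|-3,\quad p-r-3\Big\},$$
then \eqref{goal} holds for some nonzero $u\in G$. When $|A|\geq3|B|$, the coefficient $\frac76$ can be replaced by $\frac43$.
\end{theorem}

This already contains both theorems of \cite{G} quoted above. Under the density condition of the first of them, we can go considerably further.

\begin{theorem}\label{thm-high}
Let $G=\Z/p\Z$ with $p$ prime, let $A,\,B\subseteq G$ be nonempty with $|A|\geq |B|$ and $A+B\neq G$, and let $C=-(A+B)^\cmp$. If
$$|A+B|=|A|+|B|+r\leq\min\Big\{|A|+\frac32|B|-3,\quad p-9(r+3)\Big\},$$
then \eqref{goal} holds for some nonzero $u\in G$. When $|A|\geq3|B|$, the coefficient $\frac32$ can be replaced by the conjectured value $2$.
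\end{theorem}

For example, Theorem \ref{thm-high} applies to $A=B$ whenever $|2A|\leq 2.5|A|-3$ and $|A|\leq p/7$. Both theorems come from the following statement, which is symmetric in the three sets.

\begin{theorem}\label{thm-sym}
Let $G=\Z/p\Z$ with $p$ prime and let $A,\,B,\,C\subseteq G$ be nonempty with $0\notin A+B+C$. Let $n_1\leq n_2\leq n_3$ be their cardinalities and let $r=p-n_1-n_2-n_3$. Suppose one of the following holds.
\begin{itemize}
\item[1.] $n_1\geq r+3$ and $n_2\geq 6r+11$.
\item[2.] $n_1\geq r+3$, \ $n_2\geq 3r+6$ and $n_3\geq 9r+16$.
\item[3.] $n_1\geq 2r+5$ and $n_3\geq 9r+16$.
\end{itemize}
Then \eqref{goal} holds for some nonzero $u\in G$.
\end{theorem}

We do not prove Conjecture \ref{conj} in full. In particular, our argument does not reach the case in which two of the three sets have size close to $r$, nor the case in which $p$ is close to $4r$.

The proofs in \cite{SZ} and \cite{G} use Pl\"unnecke's inequality to produce an auxiliary set of small doubling, to which Fourier analysis is applied. We instead study the sequence $|B+nA|$ after replacing sets by subspaces of a field. Proposition \ref{prop-dichotomy} shows that this sequence is concave, in a strong algebraic sense, unless one can delete $s\geq1$ elements from each summand and lose at least $3s$ sums. Proposition \ref{prop-linear} shows that, in the concave case, two equal consecutive increments force $A+B$ to be isomorphic to a sumset of integers. Every other outcome gives a triple of sets with smaller $r$, and we use induction.

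Several ideas behind these two propositions are borrowed. Products of subspaces have been used as analogues of sumsets by Bachoc, Serra and Z\'emor \cite{BSZ} and by Bachoc, Couvreur and Z\'emor \cite{BCZ}, and our guiding picture is Castelnuovo theory \cite{Ha}. Differentiating at a point of maximal rank is a device going back to Flanders \cite{Fl}. The commuting operators in Proposition \ref{prop-linear} are modelled on Gotzmann's persistence theorem \cite{Go} and the flat extensions of Curto and Fialkow \cite{CF}.

\section{Preliminaries}

From now on $G=\Z/p\Z$ with $p$ prime. An \emph{interval} is a progression with difference $1$. We use the Cauchy-Davenport Theorem, $|A+B|\geq\min\{p,|A|+|B|-1\}$ for nonempty $A$ and $B$, throughout.

\subsection*{Additive Trios and Rectification}

A \textbf{trio} is a triple $(A,B,C)$ of nonempty subsets of $G$ with $0\notin A+B+C$. Its \textbf{excess} is
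$$h=p+1-|A|-|B|-|C|,$$
which is $r+1$ in the notation of the introduction. Thus $|A+B|\leq |A|+|B|+h-1$, with equality exactly when $C=-(A+B)^\cmp$, and $h\geq0$. We call the trio \textbf{structured} if there is a nonzero $u\in G$ with $\ell_u(X)\leq|X|+h$ for all $X\in\{A,B,C\}$.

A sumset $A+B$ is \textbf{rectifiable} if there are maps $\alpha:A\rightarrow\Z$ and $\beta:B\rightarrow\Z$ such that $a+b=a'+b'$ holds if and only if $\alpha(a)+\beta(b)=\alpha(a')+\beta(b')$. This is the case when $\ell_u(A)+\ell_u(B)\leq p+1$ for some $u\neq0$. The property is preserved when a summand is translated or replaced by a nonempty subset. The following consequence of Theorem \ref{thm-Z} is contained in \cite[Proposition 2.11]{G}.

\begin{proposition}\label{prop-equiv}
Let $(A,B,C)$ be a trio of excess $h$ in which one set has at least $h+2$ elements and the other two have at least $h+3$. The following are equivalent.
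\begin{itemize}
\item[1.] The trio is structured.
\item[2.] One of $A+B$, \ $B+C$, \ $C+A$ is rectifiable.
\item[3.] Each of $A+B$, \ $B+C$, \ $C+A$ is rectifiable.
\end{itemize}
\end{proposition}

\subsection*{Sets Close to an Interval}

The next two lemmas carry structure from one set of a trio to the others. They serve the same purpose here as Huicochea's reduction theorem does in \cite{G}. Both use the fact that, in any family of intervals through a common point, the union of the family is already the union of at most two members.

\begin{lemma}\label{lem-cover}
Let $X,\,Y\subseteq G$ be nonempty with $\ell_1(X)=|X|+e$. If
$$p-|X+Y|>2e\,\frac{|X+Y|}{|X|},$$
then $X+Y$ is rectifiable.
\end{lemma}

\begin{proof}
Let $I\supseteq X$ be an interval of length $|X|+e$. If some $w$ lies outside $Y+I$, then $Y$ avoids $w-I$, so $\ell_1(X)+\ell_1(Y)\leq p$ and we are done. Otherwise, take a minimal cover of $G$ by translates $v+I$ with $v\in Y$, say with $N$ members. Each member contains at most $e$ elements outside $X+Y$, so $p-|X+Y|\leq Ne$. By minimality no point lies in three members, so $N|X|\leq2|X+Y|$. These two bounds contradict the hypothesis.
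\end{proof}

\begin{lemma}\label{lem-interval}
Let $(X,Y,Z)$ be a trio of excess $H$ with $\ell_1(X)=|X|+e$. Suppose $|X|\geq H+2e+2$, \ $|Y|>e$ and $|Z|>4e$. Then
$$\ell_1(Y)\leq|Y|+H+e.$$
If also $|Y|>2e$, then $X+Y$ contains an interval of length $|X|+|Y|-e-1$.
\end{lemma}

\begin{proof}
Translating $X$ and $Z$, we may assume $X\subseteq I=[0,\ell-1]$, where $\ell=|X|+e$. Call the elements of $(X+Y)^\cmp$ \emph{misses}. There are at least $|Z|>4e$ of them. Since $|I\setminus X|=e$, each translate $v+I$ with $v\in Y$ contains at most $e$ misses, and each miss lies in at most $e$ such translates. We also have
\begin{equation}\label{XY}
|X+Y|\leq|X|+|Y|+H-1\leq 2|X|+|Y|-2e-3.
\end{equation}

Fix a miss $w_0$ and let $Y^*=\{v\in Y:\;w_0\notin v+I\}$, so that $|Y^*|\geq|Y|-e>0$. Identify $G\setminus\{w_0\}$ with an interval of integers. Each $v+I$ with $v\in Y^*$ is then a subinterval. Let $v_1=\min Y^*$, \ $v_2=\max Y^*$ and $J=[v_1,v_2+\ell-1]$. We claim that
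\begin{equation}\label{ends}
\mbox{every miss in $J$ lies in $v_1+I$ or in $v_2+I$}.
\end{equation}
If not, there is a miss $w$ with $v_1+\ell-1<w<v_2$. The sets
$$Y^-=\{v\in Y^*:\;v+\ell-1<w\}\und Y^+=\{v\in Y^*:\;v>w\}$$
are nonempty and together have at least $|Y|-2e$ elements. The sumsets $X+Y^-$ and $X+Y^+$ lie on opposite sides of $w$. Hence $|X+Y|\geq2|X|+|Y|-2e-2$, contrary to \eqref{XY}. This proves \eqref{ends}.

It follows that $J$ contains at most $2e$ misses. The translates $v+I$ with $v\in Y\setminus Y^*$ all pass through $w_0$, so their union also contains at most $2e$ misses. Thus some miss lies outside $Y+I$, and we now take this miss as $w_0$. Then $Y^*=Y$, and
$$|X|+|Y|+H-1\geq|X+Y|\geq|J|-2e=v_2-v_1+|X|-e.$$
This gives $\ell_1(Y)\leq v_2-v_1+1\leq|Y|+H+e$.

Finally, suppose $|Y|>2e$. Let $v'$ be the $(e+1)$-th smallest element of $Y$ and $v''$ the $(e+1)$-th largest. The interval $J'=[v',v''+\ell-1]$ has length at least $|Y|-2e-1+\ell=|X|+|Y|-e-1$. A point of $J'\cap(v_1+I)$ lies in $v+I$ for each of the $e+1$ smallest $v\in Y$, so it is not a miss. The same holds for points of $J'\cap(v_2+I)$, using the $e+1$ largest elements. By \eqref{ends}, $J'\subseteq X+Y$.
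\end{proof}

\subsection*{Atoms and the Dyson Transform}

We will use the Dyson transform to make the smallest set of a trio comparable in size with the excess. For this we need Hamidoune's bound on the size of a $2$-atom \cite[Theorem 2.7]{G}, which gives the following when $X$ is taken to be a $2$-atom of $A$.

\begin{theorem}\label{thm-atom}
Let $(A,B,C)$ be a trio of excess $h$ with $|A|,\,|B|,\,|C|\geq2$. Then there is some $X\subseteq G$ with $2\leq|X|\leq h+2$ and $|A+X|\leq|A|+|X|+h-1$.
\end{theorem}

\begin{lemma}\label{lem-dyson}
Let $(A,B,C)$ be a trio of excess $h$ with $2h+4\leq|A|\leq|B|$, \ $|A|+|B|\geq5h+6$ and $|C|\geq2$. Then there is a trio $(A_1,B_1,C)$ of excess $h$ with $h+2\leq|A_1|<|A|$ and $B\subseteq B_1$.
\end{lemma}

\begin{proof}
Write $a=|A|$, \ $b=|B|$ and $\rho(x)=|(A+x)\cap B|$. It is enough to find $x$ with $h+2\leq\rho(x)<a$. Indeed, $A_1=A\cap(B-x)$ and $B_1=B\cup(A+x)$ then satisfy $A_1+B_1\subseteq A+B$ and $|A_1|+|B_1|=a+b$.

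Suppose first that $B$ contains no translate of $A$. We have $\sum_x\rho(x)=ab$, while $\sum_x\rho(x)^2$ is the additive energy of $A$ and $B$, which is at least $a^2b^2/|A+B|$. Hence some $x$ has $\rho(x)\geq ab/(a+b+h-1)$. This quantity exceeds $h+1$ precisely when $(a-h-1)(b-h-1)>2h(h+1)$. Both factors on the left are at least $h+3$ and their sum is at least $3h+4$, so their product is at least $(h+3)(2h+1)$, which suffices.

Now suppose $B$ contains a translate of $A$. We claim that $|A\cap(A+u)|\geq h+2$ for some $u\neq0$. Given such a $u$, since it generates $G$ and $B\neq G$, there is some $x$ with $A+x\subseteq B$ and $A+x+u\nsubseteq B$. Then $h+2\leq\rho(x+u)<a$, as required.

Assume the claim fails. Take $X$ from Theorem \ref{thm-atom} and let $\tau=|X|-1$. If $\tau=1$, then $2a-h-1\leq|A+X|\leq a+h+1$, contradicting $a\geq2h+4$. Thus $2\leq\tau\leq h+1$. The Cauchy-Schwarz Inequality gives
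\begin{align*}
(\tau+1)^2a^2&\leq|A+X|\sum_{x,x'\in X}|(A+x)\cap(A+x')|\\
&\leq(a+\tau+h)(\tau+1)\big(a+\tau(h+1)\big),
\end{align*}
which rearranges to $a(a-h-2-h/\tau)\leq(h+1)(\tau+h)$. As $a\geq2h+4$, the left side exceeds $2(h+1)(h+2-h/\tau)$. Therefore $\tau+2h/\tau>h+4$. However, $\tau+2h/\tau$ is convex in $\tau$ and is at most $h+3$ at both $\tau=2$ and $\tau=h+1$, a contradiction.
\end{proof}

\section{Linear Growth}

Let $t$ be an indeterminate and set
$$L=\Q(t)\und K=\Q(t^p),$$
so that $[L:K]=p$. Subspaces, dimensions and duals are taken over the infinite field $K$. For subspaces $U,\,W\subseteq L$, we let $UW$ be the span of all products. For $X\subseteq G$, the boldface letter $\mathbf X$ denotes the span of the $t^x$ with $x\in X$, which does not depend on the integer representatives chosen. Thus $\dim\mathbf X=|X|$, and the space attached to $X+Y$ is $\mathbf X\bY$.

To return from subspaces to sets, let $\nu:L^\times\rightarrow G$ be the order of vanishing at $t=0$, reduced modulo $p$. This homomorphism is trivial on $K^\times$. For a subspace $U$, write $\nu(U)=\nu(U\setminus\{0\})$.

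\begin{lemma}\label{lem-val}
We have $\nu(\mathbf X)=X$ for $X\subseteq G$. For subspaces $U,\,W\subseteq L$, we have $|\nu(U)|=\dim U$ and $|\nu(U)+\nu(W)|\leq\dim UW$.
\end{lemma}

\begin{proof}
In a $K$-linear combination of elements with distinct values of $\nu$, the nonzero terms have distinct orders of vanishing. This shows that $\nu(\mathbf X)=X$ and that $|\nu(U)|\leq\dim U$. It follows that $U$ meets the space attached to $\nu(U)^\cmp$ trivially, so $\dim U\leq|\nu(U)|$. The last assertion holds because $\nu(U)+\nu(W)\subseteq\nu(UW)$.
\end{proof}

The advantage of subspaces is that two generic elements of $\bA$ can do the work of all of $\bA$, even when no two elements of $A$ do the work of $A$. The next proposition shows that any failure of this has a combinatorial cause.

\begin{proposition}\label{prop-dichotomy}
Let $A,\,B\subseteq G$ and $S=A+B$, where $|A|\geq2$ and $|S|<3|B|$. Then one of the following holds.
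\begin{itemize}
\item[1.] There are linearly independent $f,\,g\in\bA$ with $\bA\bS=f\bS+g\bS$.
\item[2.] There are integers $1\leq s\leq q$ and nonempty subsets $A_0\subseteq A'\subseteq A$ and $B'\subseteq B$ with $|A_0|=|A|-q$, \ $|A'|=|A|-s$ and $|B'|=|B|-s$ such that
$$|A'+B'|\leq|S|-2s-q\und|A_0+B|\leq|S|-q.$$
\end{itemize}
\end{proposition}

\begin{proof}
Suppose Part 1 fails. Consider the map $\bS\oplus\bS\rightarrow\bA\bS$ given by $(w,w')\mapsto fw+gw'$. Its matrix has entries linear in the coordinates of $(f,g)\in\bA^2$. Independent pairs are Zariski dense, so the map also fails to be surjective over the field of rational functions in these coordinates. Take a nonzero functional annihilating its image and clear denominators. This gives a polynomial map $(f,g)\mapsto\lambda_{f,g}\in(\bA\bS)^*$, not identically zero, such that $\lambda_{f,g}$ vanishes on $f\bS+g\bS$.

Define a polynomial map $\bA^3\rightarrow\bS^*$ by
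$$\varphi_{f,g,y}(w)=\lambda_{f,g}(yw).$$
It is linear in $y$ and is not identically zero. Since $y\bB\subseteq\bS$, we have the identities
\begin{equation}\label{ident}
\varphi_{f,g,y}(fv)=\varphi_{f,g,y}(gv)=0\quad\mbox{ for all $v\in\bB$}.
\end{equation}
We regard each $\psi\in\bS^*$ also as the bilinear form $(z,v)\mapsto\psi(zv)$ on $\bA\times\bB$. Let $s\geq1$ be the largest rank of any $\varphi_{f,g,y}$. This rank is attained on a nonempty Zariski open set, so we can fix a point $(f,g,y)$ attaining it with $f$ and $g$ independent. Write $\varphi=\varphi_{f,g,y}$ and $\lambda=\lambda_{f,g}$. Let $U\subseteq\bA$ and $W\subseteq\bB$ be the left and right kernels of $\varphi$, each of codimension $s$.

Let $U_0$ and $\Phi$ be the kernel and image of the linear map $\bA\rightarrow\bS^*$ given by $z\mapsto\varphi_{f,g,z}$. Put $q=\dim\Phi$, so that $U_0$ has codimension $q$ and contains $f$ and $g$. For $z_0\in U_0$, \ $z\in\bA$ and $v\in\bB$, we have $\varphi_{f,g,z}(z_0v)=\lambda(z_0\cdot zv)=0$. Hence $\Phi$ annihilates $U_0\bB$. In particular,
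\begin{equation}\label{dim0}
U_0\subseteq U,\quad s\leq q\und\dim U_0\bB\leq|S|-q.
\end{equation}

Let $\Psi\subseteq\bS^*$ be the image of the differential, at our fixed point, of the map $(f,g,y)\mapsto\varphi_{f,g,y}$. Every $\psi\in\Psi$ annihilates $UW$. To see this, suppose $\psi(zv)\neq0$ with $z\in U$ and $v\in W$, and border a nonzero $s\times s$ minor of $\varphi$ with the row $z$ and the column $v$. Along the line in $\bA^3$ whose direction gives $\psi$, the bordered minor is a polynomial with nonzero linear term. The rank then exceeds $s$ somewhere, contrary to the choice of $s$.

Next we bound $\dim\Psi$ from below. If $\psi$ is the derivative in the direction $(\dot f,\dot g,\dot y)$, then differentiating \eqref{ident} gives
$$\psi(fv)=-\varphi(\dot fv)\und\psi(gv)=-\varphi(\dot gv)\quad\mbox{ for all $v\in\bB$}.$$
As $\dot f$ and $\dot g$ are arbitrary and $\varphi$ has rank $s$, the map $\Psi\rightarrow\bB^*\oplus\bB^*$ sending $\psi$ to $\big(\psi(f\,\cdot),\psi(g\,\cdot)\big)$ has rank $2s$. Its kernel contains $\Phi$, which is obtained by taking $\dot f=\dot g=0$. Thus $\dim\Psi\geq2s+q$, and so
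\begin{equation}\label{dim1}
\dim UW\leq|S|-2s-q.
\end{equation}
Moreover $3s\leq\dim\Psi\leq|S|<3|B|$, so $W\neq0$. By Lemma \ref{lem-val}, \eqref{dim0} and \eqref{dim1}, Part 2 holds with $A_0=\nu(U_0)$, \ $A'=\nu(U)$ and $B'=\nu(W)$.
\end{proof}

We now show that, when two elements of $\bA$ suffice, two steps of equal growth imply rectifiability.

\begin{proposition}\label{prop-linear}
Let $A,\,Y\subseteq G$ be nonempty, and suppose $\bA\bY=f\bY+g\bY$ for some linearly independent $f,\,g\in\bA$. If
$$|A+Y|=|Y|+d\und|2A+Y|=|Y|+2d$$
with $1\leq d\leq2|A|-3$, then $A+Y$ is rectifiable.
\end{proposition}

\begin{proof}
Note that $d<p$ and $A+Y\neq G$. Let $\xi=g/f$. Since $\xi\notin K$ and $[L:K]$ is prime, $K[\xi]=L$. Put
$$\bY_n=\bY+\xi\bY+\ldots+\xi^n\bY=(f^{-1}\bA)^n\bY,$$
so that $\dim\bY_n=|Y|+nd$ for $n=0,1,2$.

\smallskip

\textbf{Step A:} \emph{A free module of rank $d$.}
Let $\bY^{(j)}=\{v:\;v,\xi v,\ldots,\xi^jv\in\bY\}$. The intersection of this decreasing chain is a proper subspace of $L$ stable under $\xi$, so it is zero. For $j\geq1$, multiplication by $\xi$ induces an injection $\bY^{(j)}/\bY^{(j+1)}\rightarrow\bY^{(j-1)}/\bY^{(j)}$. Choose bases of these quotients compatibly, starting with the largest $j$, as in the construction of a Jordan basis. This produces a basis of $\bY$ consisting of chains
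$$v_i,\;\xi v_i,\;\ldots,\;\xi^{k_i}v_i.$$
The number of chains is $\dim\bY/\bY^{(1)}=\dim\bY_1-\dim\bY=d$.

Let $T$ be a new indeterminate and let $N$ be the free $K[T]$-module with basis $e_1,\ldots,e_d$. Define a $K$-linear map $\pi:N\rightarrow L$ by $\pi(T^je_i)=\xi^jv_i$. Let $N_n$ be the span of the $T^je_i$ with $0\leq j\leq k_i+n$. Then $\pi(N_n)=\bY_n$ and $\dim N_n=|Y|+nd$. Comparing dimensions, we find that
\begin{equation}\label{inj}
\mbox{$\pi$ is injective on $N_2$}.
\end{equation}

\smallskip

\textbf{Step B:} \emph{Commuting operators.}
For $z\in f^{-1}\bA$, let $M_z$ be the $K[T]$-linear endomorphism of $N$ that sends $e_i$ to the element of $N_1$ lying over $zv_i$. Then $\pi(M_zn)=z\pi(n)$ for all $n\in N$.

We claim that $M_zN_0\subseteq N_1$. Suppose $M_zT^{j-1}e_i\in N_1$, where $1\leq j\leq k_i$. Then $M_zT^je_i$ lies in $N_2$, and its image $z\xi^jv_i$ lies in $\bY_1$, so \eqref{inj} places it in $N_1$. The claim follows by induction on $j$. Since $N_1=N_0+TN_0$, we also have $M_zN_1\subseteq N_2$. Consequently $M_zM_{z'}e_i$ and $M_{z'}M_ze_i$ are elements of $N_2$ with the same image under $\pi$. By \eqref{inj}, the operators $M_z$ commute.

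\smallskip

\textbf{Step C:} \emph{A function field of degree at most $d$.}
Let $R$ be the commutative $K[T]$-algebra of endomorphisms of $N$ generated by the $M_z$. It is finitely generated and torsion-free as a $K[T]$-module. The rule $\pi(Mn)=\theta(M)\pi(n)$ defines a $K$-algebra homomorphism $\theta:R\rightarrow L$ with $\theta(M_z)=z$. Choose a minimal prime $\mathfrak p$ of $R$ contained in $\ker\theta$. Elements of a minimal prime are zero divisors, so $\mathfrak p\cap K[T]=0$. The fraction field of $R/\mathfrak p$ is therefore $\Omega=(R/\mathfrak p)\otimes_{K[T]}K(T)$.

As $N$ is a finitely generated faithful $R$-module, the $\Omega$-vector space $\overline N=N\otimes_R\Omega$ is nonzero, by Nakayama's Lemma. It is a quotient of $K(T)^d$, whence
\begin{equation}\label{degree}
[\Omega:K(T)]\leq d<p.
\end{equation}
Let $\mathcal O\subseteq\Omega$ be the localization of $R/\mathfrak p$ at $(\ker\theta)/\mathfrak p$. Then $\theta$ induces a $K$-algebra homomorphism $\theta:\mathcal O\rightarrow L$.

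\smallskip

\textbf{Step D:} \emph{The isomorphism.}
Fix integer representatives for the elements of $A$ and $Y$. For $a\in A$, let $\mu_a$ be the image of $M_{t^a/f}$ in $\Omega$. It is a unit of $\mathcal O$, since $\theta(\mu_a)=t^a/f\neq0$. Let $\Gamma\leq\mathcal O^\times$ be the group generated by $K^\times$ and all ratios $\mu_a/\mu_{a'}$, and let $\chi=\nu\circ\theta:\Gamma\rightarrow G$. Thus $\chi(\mu_a/\mu_{a'})=a-a'$.

For $y\in Y$, let $n_y\in\overline N$ be the image of the element of $N_0$ lying over $t^y$. These vectors span $\overline N$, so $n_{y_0}\neq0$ for some $y_0\in Y$. By \eqref{inj},
\begin{equation}\label{rel}
a+y=a'+y'\mbox{ in $G$}\quad\mbox{ implies }\quad\mu_an_y\in K^\times\mu_{a'}n_{y'}.
\end{equation}
Join $y,\,y'\in Y$ when $A+y$ meets $A+y'$. This graph is connected, for otherwise the Cauchy-Davenport Theorem, applied to two parts of $Y$ with no edge between them, would give $d\geq2|A|-2$. Following a path from $y_0$ to $y$ and using \eqref{rel}, we obtain $n_y=\beta(y)n_{y_0}$ with $\beta(y)\in\Gamma$ and $\chi(\beta(y))=y-y_0$. Fix $a_0\in A$ and put $\alpha(a)=\mu_a/\mu_{a_0}$. By \eqref{rel}, the class of $\alpha(a)\beta(y)$ in $\Gamma/K^\times$ depends only on $a+y$. Furthermore,
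\begin{equation}\label{recover}
\chi\big(\alpha(a)\beta(y)\big)=a+y-a_0-y_0.
\end{equation}

Suppose $\gamma\in\Gamma$ has finite order modulo $K^\times$. Then $\gamma$ is algebraic over $K$. Its minimal polynomial stays irreducible over $K(T)$, so it has degree less than $p$ by \eqref{degree}. The element $\theta(\gamma)\in L$ is a root of the same polynomial. Since $[L:K]=p$ is prime, $\theta(\gamma)\in K$, and $\chi(\gamma)=0$.

Thus $\chi$ factors through the quotient $\Lambda$ of $\Gamma/K^\times$ by its torsion subgroup, and $\Lambda$ is free abelian of finite rank. In view of \eqref{recover}, the elements $\alpha(a)\beta(y)$ and $\alpha(a')\beta(y')$ agree in $\Lambda$ if and only if $a+y=a'+y'$. Composing $\alpha$ and $\beta$ with a homomorphism $\Lambda\rightarrow\Z$ that is injective on this finite set of products completes the proof.
\end{proof}

\section{Optimal Density}

We first prove a statement whose hypotheses are suited to induction on the excess. For integers $h\geq0$ and $a\geq h+2$, define
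$$m(a,h)=\left\{\begin{array}{ll}3h+2&\mbox{if $a\leq2h+1$},\\[2pt]\frac12(a+h+3)&\mbox{if $a\geq2h+2$}.\end{array}\right.$$
In both cases $m(a,h)\geq\frac12(a+h+3)>h+2$. We will also need that
\begin{equation}\label{mono}
m(a-s,h')\leq m(a,h)-s\quad\mbox{ whenever $s\geq0$ and $0\leq h'\leq h-s$}.
\end{equation}
Indeed, if $a-s\geq2h'+2$, then the left side is at most $\frac12(a+h+3)-s$. Otherwise $a\leq2h+1$, and \eqref{mono} reads $3h'+2\leq3h+2-s$.

\begin{theorem}\label{thm-tech}
Let $(A,B,C)$ be a trio of excess $h$ with $|A|\geq h+2$, and let $m=m(|A|,h)$ and $d=|A|+h-1$. Suppose that either
\begin{itemize}
\item[(i)] $|B|\geq m$ and $|C|\geq m+2d$, or
\item[(ii)] $|B|\geq m+d$ and $|C|\geq m+d$.
\end{itemize}
Then the trio is structured.
\end{theorem}

\begin{proof}
We use induction on $h$, and for each $h$ we treat (i) before (ii). Write $a=|A|$, \ $b=|B|$, \ $c=|C|$ and $S=A+B$. Since $m>h+2$, Proposition \ref{prop-equiv} reduces our task to showing that one of $A+B$, \ $B+C$, \ $C+A$ is rectifiable.

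If $C\neq-S^\cmp$, then $(A,B,-S^\cmp)$ has smaller excess and satisfies the hypotheses by \eqref{mono}, so $A+B$ is rectifiable by induction. We may therefore assume $C=-S^\cmp$, which means $|S|=b+d$. From $2b\geq a+h+3$ we get $|S|<3b$, so Proposition \ref{prop-dichotomy} applies.

\subsection*{CASE 1} Part 1 of Proposition \ref{prop-dichotomy} holds.

Let $S_n=B+nA$ and $d_n=|S_{n+1}|-|S_n|$, so that $S_0=B$, \ $S_1=S$ and $d_0=d$. Multiplying $\bA\bS=f\bS+g\bS$ by powers of $\bA$ gives $\bS_{n+1}=f\bS_n+g\bS_n$ for $n\geq1$. Both summands contain $fg\bS_{n-1}$, so $|S_{n+1}|\leq2|S_n|-|S_{n-1}|$. Hence
$$d_2\leq d_1\leq d.$$

Suppose (i) holds. If $d_2=d$, then also $d_1=d$. As $1\leq d\leq2a-3$, Proposition \ref{prop-linear} with $Y=S$ shows that $A+S$ is rectifiable. If $d_2<d$, consider $(A,-S_3^\cmp,S_2)$. We have
$$|S_3^\cmp|=c-d_1-d_2\geq m\und|S_2|=b+d+d_1\geq m+2d_2.$$
This is therefore a trio, of excess $d_2-a+1<h$, and it satisfies (i) by \eqref{mono}. By induction, $A+S_2$ is rectifiable. Since $S$ and $S_2$ contain translates of $B$, the sumset $A+B$ is rectifiable in either event.

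Suppose (ii) holds. Then $|S_2^\cmp|=c-d_1\geq m$ and $|S|=b+d\geq m+2d$. Thus $(A,-S_2^\cmp,S)$ is a trio of excess $d_1-a+1\leq h$ satisfying (i). It is structured, so $A+S$ is rectifiable, and so is $A+B$.

\subsection*{CASE 2} Part 2 of Proposition \ref{prop-dichotomy} holds.

Let $s$, $q$, $A_0$, $A'$ and $B'$ be as given there, and let $C'=-(A'+B')^\cmp\supseteq C$. The excess $h'$ of the trio $(A',B',C')$ satisfies
\begin{equation}\label{hprime}
0\leq h'\leq h-q\leq h-s<h.
\end{equation}
Hence $|A'|=a-s\geq h'+2$. By \eqref{mono}, the new trio satisfies whichever of (i) and (ii) held for $(A,B,C)$, so it is structured by induction. Multiplying all our sets by a nonzero residue, we may assume the common difference is $1$. Thus
\begin{equation}\label{short}
\ell_1(A')\leq|A'|+h'\und\ell_1(B')\leq|B'|+h',
\end{equation}
and the bound $\ell_1(C')\leq|C'|+h'$ says that
\begin{equation}\label{long}
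\mbox{$A'+B'$ contains an interval of length $|A'|+|B'|-1$}.
\end{equation}

\smallskip

\textbf{CASE 2.1:} $b\geq3h+2$.

Let $x=|B'|=b-s$ and $e=\ell_1(B')-x$. By \eqref{hprime} and \eqref{short}, $e\leq h-s$. The trio $(B',A,C)$ has excess $H=h+s$, and
\begin{equation}\label{margin}
H+2e+2\leq3h+2-s\leq x.
\end{equation}
Also $a>e$ and $c\geq m+d>4h\geq4e$. Lemma \ref{lem-interval} therefore gives $\ell_1(A)\leq a+H+e$.

We claim that $S$ contains an interval of length $a+x-e-1$. If $a>2e$, this is the second assertion of Lemma \ref{lem-interval}. If $a\leq2e$, then $h<2e$, so $s\leq h-e<e$, and the claim follows from \eqref{long}. Since $-C$ avoids this interval, \eqref{margin} yields
$$\ell_1(A)+\ell_1(C)\leq(a+H+e)+p-(a+x-e-1)\leq p-1.$$
Hence $A+C$ is rectifiable.

\smallskip

\textbf{CASE 2.2:} $b\leq3h+1$.

Since $b\geq m$, we must have $a\geq2h+2$. Then $m\geq\frac12(3h+5)$ and $d\geq3h+1$. So (ii) is impossible, (i) holds, and $c>6h+3$.

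Let $X=A'$ if $2s\leq h$, and let $X=A_0$ if $2s>h$. Put $x=|X|$, \ $e=\ell_1(X)-x$ and $Z=-(X+B)^\cmp\supseteq C$, and let $H$ be the excess of the trio $(X,B,Z)$. By \eqref{hprime} and \eqref{short}, $\ell_1(X)\leq\ell_1(A')\leq a-s+h-q$. As $x\geq a-q$, we obtain
$$e\leq h-s\und|X+B|=x+b+H-1\leq x+3h+H.$$
If $2s\leq h$, then $x\geq2h+2-s$ and $H\leq h+s$, so
$$2e\,\frac{|X+B|}{x}\leq2(h-s)\,\frac{6h}{2h-s}\leq6h.$$
If $2s>h$, then $x=a-q\geq h+2$, and the bound $|A_0+B|\leq|S|-q$ gives $H\leq h$, so
$$2e\,\frac{|X+B|}{x}\leq5h.$$
In both cases $p-|X+B|\geq c>6h$, and Lemma \ref{lem-cover} shows that $X+B$ is rectifiable.

In both cases we also have $x\geq H+2$ and $H\leq\frac32h$. The latter gives $b\geq m\geq H+\frac52$, so $b\geq H+3$, and likewise $|Z|\geq H+3$. Proposition \ref{prop-equiv} thus applies to $(X,B,Z)$ and shows that $B+Z$ is rectifiable. Hence so is $B+C$, which completes the proof.
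\end{proof}

It remains to remove the dependence of the hypotheses on $|A|$.

\begin{proof}[Proof of Theorem \ref{thm-sym}]
Relabel the sets so that $a=|A|$, \ $b=|B|$ and $c=|C|$ satisfy $a\leq b\leq c$. The excess is $h=r+1$, and $a\geq h+2$. Hypothesis 1 says $b\geq6h+5$. Hypothesis 2 says $b\geq3h+3$ and $c\geq9h+7$. Hypothesis 3 says $a\geq2h+3$ and $c\geq9h+7$. In every case $b\geq h+3$, so Proposition \ref{prop-equiv} is available.

Suppose first that $a\geq2h+4$ and $a+b\leq5h+5$. Then $b\leq3h+1$, so Hypothesis 3 holds. We have $m(a,h)=\frac12(a+h+3)\leq b$. Since $a\leq\frac12(5h+5)$, we also have
$$m(a,h)+2(a+h-1)=\frac{5(a+h)-1}{2}\leq\frac{35h+23}{4}\leq c.$$
So Theorem \ref{thm-tech}(i) applies.

Otherwise, apply Lemma \ref{lem-dyson} repeatedly for as long as the first set has at least $2h+4$ elements. Each application preserves the sum of the first two cardinalities, so the hypotheses of the lemma persist. We arrive at a trio $(A_1,B_1,C)$ of excess $h$ with $h+2\leq|A_1|\leq2h+3$ and $B\subseteq B_1$. Its parameters in Theorem \ref{thm-tech} satisfy
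$$m\leq3h+3\und d\leq3h+2.$$
Under Hypothesis 1, condition (ii) holds. Under Hypothesis 2, condition (i) holds. Under Hypothesis 3, we have $c\geq m+2d$, and (i) follows once we check that $|B_1|\geq m$. If Lemma \ref{lem-dyson} was applied at least once, then $|B_1|\geq(5h+6)-(2h+3)\geq m$. If it was not, then $a=2h+3$ and $m=\frac12(3h+6)\leq a\leq b$.

Thus $(A_1,B_1,C)$ is structured. It follows that $B_1+C$ is rectifiable, hence so is $B+C$, and Proposition \ref{prop-equiv} gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-high}]
We have $r=p-|A|-|B|-|C|\geq-1$ and $|C|\geq9(r+3)$. The coefficient $\frac32$ gives $|A|\geq|B|\geq2(r+3)$, so Theorem \ref{thm-sym}.3 applies. If $|A|\geq3|B|$, the coefficient $2$ gives $|B|\geq r+3$ and $|A|\geq3(r+3)$, so Theorem \ref{thm-sym}.2 applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-optimal}]
Here $|C|\geq r+3$. The coefficient $\frac76$ gives $|A|\geq|B|\geq6(r+3)$, so Theorem \ref{thm-sym}.1 applies. If $|A|\geq3|B|$, the coefficient $\frac43$ gives $|B|\geq3(r+3)$ and $|A|\geq9(r+3)$, so Theorem \ref{thm-sym}.2 applies.
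\end{proof}

\end{document}
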